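\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\defeq}{\stackrel{\textnormal{def}}{=}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\N{{\mathbb N}}
\def\O{{\mathcal O}}
\def\mcA{{\mathcal A}}
\def\mcC{{\mathcal C}}
\def\mcE{{\mathcal E}}
\def\mcF{{\mathcal F}}
\def\mcL{{\mathcal L}}
\def\mcP{{\mathcal P}}
\def\mcV{{\mathcal V}}
\def\mfc{{\mathfrak c}}
\def\p{{\mathfrak p}}
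\def\mfI{{\mathfrak I}}
\def\e{{\mathbf e}}
\newcommand{\Sel}{\textnormal{Sel}}
\newcommand{\Ht}{\textnormal{Ht}}
\newcommand{\Gal}{\textnormal{Gal}}
\newcommand{\PGL}{\textnormal{PGL}}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\ob}{\textnormal{ob}}
\newcommand{\vol}{\textnormal{vol}}
\newcommand{\nr}{\textnormal{nr}}
\newcommand{\Prob}{\textnormal{Prob}}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Ranks of elliptic curves in the large degree limit]{Ranks of elliptic curves of bounded height over number fields of large degree\\
\textnormal{\small With Applications to the Minimalist Conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\varepsilon>0$ we find number fields over which the average rank of all elliptic curves, ordered by naive height, is at most $1/2+\varepsilon$, and over which the $2^\infty$-Selmer coranks $0$ and $1$ each have lower density at least $1/2-\varepsilon$. These fields include $100\%$ of the totally real quadratic extensions of any totally real field of large enough degree, as well as a finite extension of any given number field. Over the same fields, and up to $\varepsilon$, the $2$-Selmer ranks follow the Poonen--Rains distribution and the root numbers are equidistributed. All results are unconditional.
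\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ranks of elliptic curves over number fields}

In 1992, Brumer \cite{Bru92} counted the elliptic curves over $\Q$ of bounded height in order to give a conditional bound for their average analytic rank. Over a general number field the counting problem concerns rational points on the weighted projective stack $\mcP(4,6)$. It was solved by Deng \cite{Den98}, and Phillips \cite{Phi22} showed how to impose local conditions and level structures. A principal use of such counts is to study the \emph{minimalist conjecture}, which predicts that half of all elliptic curves have rank $0$ and half have rank $1$, so that the average rank is $1/2$. The heuristics of Poonen and Rains \cite{PR12} and of Bhargava, Kane, Lenstra, Poonen, and Rains \cite{BKLPR15} refine this prediction. In this article we prove the Selmer group form of the minimalist conjecture, up to an arbitrarily small error, over a large class of number fields. We first set up the notation needed for the statement.

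Let $K$ be a number field of degree $d$. For a place $v$, let $|\cdot|_v$ be the absolute value on $K_v$ that appears in the product formula. If $v$ is finite, let $\p_v$ be its prime ideal and $q_v$ the norm of $\p_v$. The \textbf{naive height} of the elliptic curve $E:y^2=x^3+ax+b$ over $K$ is
\[
\Ht(E)\defeq \frac{\prod_{v\mid\infty}\max\{|a|_v^3,|b|_v^2\}}{N_{K/\Q}(\mfI(a,b))^{12}},
\qquad\text{where}\quad
\mfI(a,b)\defeq\prod_{v\nmid\infty}\p_v^{\min\{\lfloor v(a)/4\rfloor,\lfloor v(b)/6\rfloor\}}.
\]
Let $\mcE_K(B)$ be the finite set of isomorphism classes of elliptic curves over $K$ of height at most $B$. Let $s(E)$ be the dimension of the $2$-Selmer group $\Sel_2(E)$, and let $r_{2^\infty}(E)$ be the $\Z_2$-corank of the $2^\infty$-Selmer group. Then $\rank E(K)\leq r_{2^\infty}(E)$, with equality exactly when the $2$-primary part of the Tate--Shafarevich group is finite. The probability that Poonen and Rains assign to the event $s(E)=j$ is
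\[
\rho_j\defeq\prod_{i\geq 0}(1+2^{-i})^{-1}\prod_{i=1}^j\frac{2}{2^i-1}.
\]
Throughout, $p$ denotes either $\infty$ or a prime $p\geq 5$, and $\Q_\infty=\R$.

\begin{theorem}\label{thm:Main}
For every $p$ and every $\varepsilon>0$ there is an integer $r$ with the following property. Let $F$ be a number field with $r$ distinct places $w_1,\dots,w_r$ of completion $\Q_p$. Order by discriminant the quadratic extensions $K/F$ in which $w_1,\dots,w_r$ split. Then for $100\%$ of these fields $K$, and for all $B$ sufficiently large in terms of $K$:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item for $j\in\{0,1\}$, the proportion of $E\in\mcE_K(B)$ with $r_{2^\infty}(E)=j$ is at least $1/2-\varepsilon$;
\item the average of $\rank E(K)$ over $\mcE_K(B)$ is at most $1/2+\varepsilon$;
\item for every $j\geq0$, the proportion of $E\in\mcE_K(B)$ with $s(E)=j$ is within $\varepsilon$ of $\rho_j$;
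\item the proportion of $E\in\mcE_K(B)$ with root number $1$ is within $\varepsilon$ of $1/2$.
\end{enumerate}
The same conclusions hold for $K=F(\sqrt D)$, for $100\%$ of the squarefree integers $D$ that are squares in $\Q_p$.
\end{theorem}

In particular, over these fields the proportion of elliptic curves of rank $0$ is at least $1/2-\varepsilon$, and the proportion of rank at least $2$ is at most $2\varepsilon$. Taking $p=\infty$, the theorem covers $100\%$ of the totally real quadratic extensions of every totally real field of degree at least $r$. It also covers many multiquadratic fields. Allowing $p$ to be finite gives the following consequence.

\begin{corollary}\label{cor:Tower}
Every number field $K_0$ is the base of a tower of number fields $K_0\subset K_1\subset K_2\subset\cdots$ such that
\[
\limsup_{n\to\infty}\ \limsup_{B\to\infty}\ \frac{1}{\#\mcE_{K_n}(B)}\sum_{E\in\mcE_{K_n}(B)}\rank E(K_n)\leq\frac12,
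\]
and along which the upper and lower densities of each of the coranks $r_{2^\infty}=0$ and $r_{2^\infty}=1$ tend to $1/2$. If $K_0$ is totally real, then every $K_n$ may be taken totally real.
\end{corollary}

Table \ref{tab:Bounds} compares Theorem \ref{thm:Main} with the earlier unconditional bounds. These bounds come from the average sizes of $n$-Selmer groups for $n\leq 5$, which cannot yield the value $1/2$. As far as we know, no bound below $0.88$ was known over any number field.

\begin{table}[h]
\centering
\begin{tabular}{ccc}
\hline
Field & Bound for the average rank & Source\\
\hline
$\Q$ & $1.5$ & Bhargava and Shankar \cite{BS15}\\
$\Q$ & $0.885$ & Bhargava and Shankar \cite{BS13}\\
any number field & $1.5$ & Shankar \cite{Sha13}\\
any number field & $1.05$ & Bhargava, Shankar, and Wang \cite{BSW26}\\
as in Theorem \ref{thm:Main} & $0.5+\varepsilon$ & this article\\
\hline
\end{tabular}
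\caption{Average ranks of elliptic curves ordered by height}
\label{tab:Bounds}
\end{table}

On the analytic side, Phillips \cite{Phi25} bounded the average analytic rank by $(9d+1)/2$, assuming modularity and the Generalized Riemann Hypothesis.

Over function fields, the minimalist conjecture and its refinements are known in various limits in which the constant field grows. See the work of Feng, Landesman, and Rains \cite{FLR23} for the family of all elliptic curves, and that of Ellenberg and Landesman \cite{EL23} for twist families. Theorem \ref{thm:Main} is a number field counterpart of these results, with the degree playing the part of the size of the constant field. In our theorem the field is fixed before the height tends to infinity.

For the quadratic twists of a single curve, Smith \cite{Smi22a,Smi22b,Smi25} proved that the $2^\infty$-Selmer corank is almost always at most $1$, for every curve over $\Q$ and under mild hypotheses over number fields. There the curve is fixed and the twists tend to infinity. His results therefore do not apply to the family of all curves ordered by height, in which each $j$-invariant has density zero.

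\begin{remark}
We do not prove the minimalist conjecture over any single field, and we obtain nothing new over $\Q$. Our proof uses compactness, and we give no value for $r$. To conclude from part (a) that about half of the curves have Mordell--Weil rank $1$, one would also need the finiteness of Tate--Shafarevich groups.
\end{remark}

\subsection{Selmer groups in cubes of twists}

Twisting by a quadratic character that is unramified at every finite place preserves the naive height. A field with many such characters thus has a large group $(\Z/2\Z)^r$ acting on $\mcE_K(B)$. This extends the use of the twist by $-1$ in the work of Wong \cite{Won01} and of Bhargava and Shankar \cite{BS13}. We choose the characters so that many of them change the $2$-Selmer conditions of a typical curve at exactly one place. Part (c) then follows from a first moment and the Markov chain of Swinnerton-Dyer \cite{SD08} and of Klagsbrun, Mazur, and Rubin \cite{KMR14}.

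The main difficulty is part (a). We take from Smith the idea that the higher Selmer groups in a cube of twists are linked by congruences. (Interpolation over families of quadratic twists is also used by Burungale and Tian \cite{BT26}, following work of OpenAI.) Smith obtains randomness by varying the primes of the twist, using the Chebotarev density theorem and the large sieve. This is not possible here, since our characters are fixed while the curve varies.

We show instead that randomness modulo $2$ is already enough. The Selmer coranks in a cube are bounded by the coranks of the principal submatrices of one matrix, whose entries depend $2$-adically analytically on the twist (Proposition \ref{prop:Interpolation}). Modulo $2$ this matrix is the adjacency matrix of a quasirandom graph, in the sense of \cite{CGW89}. We know nothing else about it. Theorem \ref{thm:Exchangeable}, which may be of independent interest, says that these two facts make corank at least $2$ rare. Its proof uses the Aldous--Hoover theorem and a variant of a Ramsey argument of Alon and Beigel \cite{AB01}.

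\subsection{Organization}

Section \ref{sec:Prelim} recalls what we need about counting elliptic curves and about Selmer groups.
In Section \ref{sec:Twists} we construct the unramified twists and interpolate their Selmer groups.
In Section \ref{sec:Moment} we count Selmer elements with prescribed localizations.
Section \ref{sec:Matrices}, which involves no arithmetic, contains the result on random matrices.
In Section \ref{sec:Ranks} we prove Theorem \ref{thm:Main} and Corollary \ref{cor:Tower}.

\section{Preliminaries on elliptic curves}\label{sec:Prelim}

\subsection{Counting elliptic curves}\label{subsec:Counting}

Let $\A_K$ be the adele ring and $K_\infty\defeq\prod_{v\mid\infty}K_v$. Choose Haar measures on the $K_v$ so that almost every $\O_v$ has volume $1$ and $\A_K/K$ has volume $1$. For $\lambda>0$ let $\lambda\ast(a,b)\defeq(\lambda^4a,\lambda^6b)$, where $\lambda$ acts only at the infinite places. We always take $\lambda=B^{1/12d}$. Let $\Delta\defeq-16(4a^3+27b^2)$, and let $\Delta_{\min}$ denote a local minimal discriminant.

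We use the following form of the count in \cite{Den98} and \cite[\S4]{Phi22}. There is a bounded set $\mcF\subset K_\infty^2$, with boundary of measure zero, which is defined by conditions on the numbers $\max\{|a|_v^3,|b|_v^2\}$ and has the following property. Let $\mfc$ run through integral representatives of the ideal classes, and put
\[
\Omega_\mfc\defeq\left(N_{K/\Q}(\mfc)^{1/d}\ast\mcF\right)\times\prod_{v\nmid\infty}\left\{(a,b)\in K_v^2:\min\{\lfloor v(a)/4\rfloor,\lfloor v(b)/6\rfloor\}=v(\mfc)\right\}.
\]
Then every $E\in\mcE_K(B)$ with $ab\neq0$ has the same positive number of models in the disjoint union of the sets $K^2\cap(\lambda\ast\Omega_\mfc)$.

By a \textbf{local condition} we mean either a condition on the sign of $\Delta$ at a real place, or a condition on the isomorphism class of $E$ over $K_v$, for finite $v$, that defines a subset of $K_v^2$ with boundary of measure zero. If $\Omega\subseteq\Omega_\mfc$ is defined by finitely many local conditions, then
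\begin{equation}\label{eq:Count}
\#\left(K^2\cap(\lambda\ast\Omega)\right)=(\vol(\Omega)+o(1))B^{5/6}.
\end{equation}
Local conditions at different places are independent, with densities that depend only on the completions. For real places this holds because the sign of $\Delta$ is unchanged by weighted scaling at each place.

We call $E$ \textbf{generic} if $ab\neq0$ and $E(K)[2]=0$.

\begin{lemma}\label{lem:Negligible}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item There are $O_K(B^{1/2})$ non-generic curves in $\mcE_K(B)$, and each has rank $O_K(\log B)$.
\item Let $Y\geq3$ be an integer. The curves with $v(\Delta_{\min})\geq2$ at some place $v$ above a prime greater than $Y$ have upper density at most $2d/Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are $O(B^{1/3})$ choices for $a$ and $O(B^{1/2})$ choices for $b$, which deals with $ab=0$. A root $x_0\in K$ of the cubic is an algebraic integer with all conjugates $O(\lambda^2)$, so there are $O(B^{1/6})$ choices for it. The pair $(a,x_0)$ determines $b$. By $2$-descent, the rank is bounded by a constant times one plus the number of bad primes plus the $2$-ranks of the class groups of the factors of $K[x]/(x^3+ax+b)$. By Minkowski's bound this is $O(\log B)$.

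(b) For a single $v\nmid 6$ the density is at most $2q_v^{-2}$, and these numbers sum to at most $2d/Y$. It remains to show that the places with $q_v>Z$ contribute an upper density tending to $0$ as $Z\to\infty$. Suppose that $\p_v\nmid6\mfc$, that $ab\Delta\neq0$, and that $\p_v^2\mid\Delta$. Then $q_v\ll B^{1/2}$. Either $\p_v$ divides both $a$ and $b$, or $a$ confines $b$ to at most two classes modulo $\p_v^2$. So there are $O(B^{5/6}q_v^{-2}+B^{1/3})$ such pairs. The sum over $v$ is $O(B^{5/6}(1/Z+1/\log B))$.
\end{proof}

\subsection{Selmer groups}\label{subsec:Selmer}

Let $\mcL_v(E)\subseteq H^1(K_v,E[2])$ be the image of the Kummer map. For a quadratic character $\chi$ we identify $E^\chi[2]$ with $E[2]$. The following facts are standard.
\begin{enumerate}[label=(S\arabic*)]
\item The action of $E[2]$ on the $x$-line gives a map $\ob_v:H^1(K_v,E[2])\to H^1(K_v,\PGL_2)\subseteq\F_2$. This is a non-degenerate quadratic form, and it is unchanged by twisting. The subspace $\mcL_v(E)$ is isotropic of half the dimension, and has order $|2|_v^{-1}\#E(K_v)[2]$. See \cite[\S4]{PR12} and \cite[\S5]{KMR13}.
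\item Let $\Sigma$ be a finite set of places. The classes in $H^1(K,E[2])$ that lie in $\mcL_v(E)$ for all $v\notin\Sigma$ map onto a subspace of $\bigoplus_{v\in\Sigma}H^1(K_v,E[2])$ that is isotropic for $\sum\ob_v$ and has half the dimension. This follows from Poitou--Tate duality; see \cite[\S\S2--3]{KMR13}.
\item If $v$ is finite and odd and $v(\Delta_{\min})\leq1$, then $\mcL_v(E)$ is the group of unramified classes, and $E(K_v^{\nr})$ is $2$-divisible.
\item If $\chi$ cuts out the quadratic extension $L/K_v$, then $\mcL_v(E)\cap\mcL_v(E^\chi)$ is the Kummer image of the norm group $N_{L/K_v}E(L)$. See \cite{Kra81} or \cite[Lemma 2.9]{MR10}.
\item If $E(K)[2]=0$, then $s(E)-r_{2^\infty}(E)$ is even and non-negative, by the Cassels--Tate pairing.
\end{enumerate}

Let $v$ be a place with $K_v=\Q_p$. Let $\epsilon_v$ be the sign character if $p=\infty$, and the unramified quadratic character otherwise.

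\begin{definition}[Pivots]
If $p=\infty$, then $v$ is a \textbf{pivot} for $E$ when $\Delta>0$ at $v$, and is \textbf{neutral} when $\Delta<0$. If $p$ is finite, then $v$ is a \textbf{pivot} when $E$ has multiplicative reduction, $v(\Delta_{\min})=2$, and $\Delta$ is not a square in $K_v$. It is \textbf{neutral} when $E$ has good reduction.
\end{definition}

Both conditions are unchanged on twisting by $\epsilon_v$, and both have a positive density depending only on $p$. At a neutral real place, (S1) gives $H^1(K_v,E[2])=0$.

\begin{lemma}\label{lem:Pivot}
At a pivot, $H^1(K_v,E[2])$ has dimension $2$, and $\mcL_v(E)$ and $\mcL_v(E^{\epsilon_v})$ are its two distinct isotropic lines.
\end{lemma}

\begin{proof}
If $v$ is real, then $\#E(K_v)[2]=4$ and the norm group is the identity component $2E(\R)$. If $v$ is finite, then after twisting we may assume that $E$ is a Tate curve, with a non-square parameter $q$ of valuation $2$. Then $\#E(K_v)[2]=2$. The cokernel of the norm is $K_v^\times/q^\Z N_{L/K_v}L^\times$, which has order $2$, so the norm group is again $2E(K_v)$. In both cases (S1) and (S4) show that the two Kummer images are distinct isotropic lines. By non-degeneracy the third line is not isotropic.
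\end{proof}

\section{Unramified twists}\label{sec:Twists}

\subsection{Rich number fields}

Fix $r\geq1$. Let $Y\defeq\max\{3,rd,p\}$, where $p$ is omitted if it is infinite. Call a place \textbf{small} if it is infinite or lies above a prime at most $Y$.

\begin{definition}[Rich field]
The field $K$ is \textbf{$(p,r)$-rich} if there are distinct places $v_1,v_1',\dots,v_r,v_r'$ of completion $\Q_p$, and quadratic characters $\chi_1,\dots,\chi_r$ of $K$, such that each $\chi_i$ is unramified at all finite places, non-trivial at $v_i$ and $v_i'$, and trivial at every other small place.
\end{definition}

\begin{proposition}\label{prop:Rich}
Let $F$ have $r$ distinct places $w_1,\dots,w_r$ of completion $\Q_p$. Then $100\%$ of the quadratic extensions of $F$ in which all $w_i$ split are $(p,r)$-rich. So is $F(\sqrt D)$ for $100\%$ of the squarefree $D\in\Z$ that are squares in $\Q_p$.
\end{proposition}

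\begin{proof}
Define $Y$ using $d=2[F:\Q]$. Let $\mathcal S_i$ be the set of prime ideals of $F$ that are not small and have a generator $\varpi$ with the following properties. At $w_i$ it is negative if $p=\infty$, and a non-square unit otherwise. At every other small place it is a square. The set $\mathcal S_i$ contains the primes of a ray class, so $\sum_{\p\in\mathcal S_i}N(\p)^{-1}$ diverges.

Suppose that $K/F$ is ramified at some $(\varpi)\in\mathcal S_i$. Then $\varpi$ has even valuation at every finite place of $K$, and it is a square at the places above $2$. Hence $K(\sqrt\varpi)/K$ is unramified at all finite places. Its character is a valid choice of $\chi_i$, with $v_i$ and $v_i'$ the places above $w_i$.

For quadratic extensions ordered by discriminant, the local behaviors at finitely many places are independent, and an odd prime $\p$ ramifies with probability $1/(N(\p)+1)$ \cite{DW88}. So $100\%$ of our extensions ramify at a prime in each $\mathcal S_i$. Similarly, for each $i$, $100\%$ of the integers $D$ are divisible by a prime that is unramified in $F$ and lies below a member of $\mathcal S_i$.
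\end{proof}

\subsection{Cubes of twists}\label{subsec:Cubes}

For the rest of this section and in Section \ref{sec:Moment}, the field $K$ is $(p,r)$-rich. For $J\subseteq\{1,\dots,r\}$ put $\chi_J\defeq\prod_{i\in J}\chi_i$ and $E^J\defeq E^{\chi_J}$. Define
\[
R(E)\defeq\{i: v_i\text{ is a pivot for $E$ and $v_i'$ is neutral for $E$}\}.
\]
The events $i\in R(E)$ are independent, with a common density $\theta>0$ that depends only on $p$. Let $\mcE^\ast(B)$ be the set of generic $E\in\mcE_K(B)$ such that $\#R(E)\geq\theta r/2$ and $v(\Delta_{\min})\leq1$ at every place that is not small. By Lemma \ref{lem:Negligible} and Chebyshev's inequality,
\begin{equation}\label{eq:Star}
\liminf_{B\to\infty}\frac{\#\mcE^\ast(B)}{\#\mcE_K(B)}\geq1-O_p(1/r).
\end{equation}

\begin{lemma}\label{lem:Twist}
Let $E\in\mcE^\ast(B)$ and $J\subseteq R(E)$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item We have $E^J\in\mcE^\ast(B)$ and $R(E^J)=R(E)$.
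\item We have $\mcL_v(E^J)=\mcL_v(E)$ unless $v=v_i$ for some $i\in J$.
\item For $i\in R(E)$, the curves $E$ and $E^{\{i\}}$ have opposite root numbers.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The character $\chi_J$ cuts out $K(\sqrt\delta)$, where $(\delta)=\mathfrak d^2$ is the square of an ideal. Replacing $(a,b)$ by $(\delta^2a,\delta^3b)$ multiplies $\mfI(a,b)$ by $\mathfrak d$, and multiplies the numerator of the height by $|N_{K/\Q}(\delta)|^6=N_{K/\Q}(\mathfrak d)^{12}$. So the height is unchanged. The other conditions are preserved by twists that are unramified at finite places.

(b) At any other place, either $\chi_J$ is trivial, or $v$ is real and neutral, or (S3) applies to both curves.

(c) Write $\chi=\chi_i$, and let $f_v$ be the conductor exponent of $E$. Twisting by $\chi$ does not change the local root numbers at infinite places. At a finite place where $\chi$ is non-trivial, it multiplies the local root number by $(-1)^{f_v}$. At each such place other than $v_i$ we have $f_v=v(\Delta_{\min})$, so this factor is $\chi_v(\Delta)$. Now apply $\prod_v\chi_v(\Delta)=1$. If $p=\infty$, the total change is $\chi_{v_i}(\Delta)\chi_{v_i'}(\Delta)=-1$. If $p$ is finite, it is $(-1)^{f_{v_i}}\chi_{v_i}(\Delta)=-1$.
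\end{proof}

Suppose that $v_i$ is a pivot for all $i$ in a set $R$. Let $\Sel^R(E)$ be the group of classes in $H^1(K,E[2])$ that lie in $\mcL_v(E)$ at all places other than the $v_i$ with $i\in R$. For $i\in R$, let $P_i$ and $Q_i$ be the linear forms on $H^1(K_{v_i},E[2])$ with kernels $\mcL_{v_i}(E)$ and $\mcL_{v_i}(E^{\{i\}})$. By Lemma \ref{lem:Pivot} they are coordinates, and $\ob_{v_i}=P_iQ_i$. We apply them to global classes by localizing. For $E\in\mcE^\ast(B)$ and $J\subseteq R=R(E)$, Lemma \ref{lem:Twist} gives
\begin{equation}\label{eq:SelJ}
\Sel_2(E^J)=\{\xi\in\Sel^R(E): P_i(\xi)=0\text{ for }i\notin J,\ \ Q_i(\xi)=0\text{ for }i\in J\}.
\end{equation}
Passing from $E$ to $E^J$ interchanges $P_i$ and $Q_i$ for $i\in J$. We write $M_J$ for the principal $J\times J$ submatrix of a matrix $M$.

\begin{lemma}\label{lem:Linear}
Let $E\in\mcE^\ast(B)$ and $J\subseteq R=R(E)$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
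\item If $(Q_i)_{i\in J}:\Sel_2(E)\to\F_2^J$ is surjective, then its kernel is $\Sel_2(E^J)$.
\item If $Q_i$ vanishes on $\Sel_2(E)$, then $s(E^{\{i\}})=s(E)+1$.
\item Suppose that $s(E)=0$. Then $P=(P_i):\Sel^R(E)\to\F_2^R$ is an isomorphism, and $Q=\overline AP$ for an alternating matrix $\overline A=\overline A(E)$. We have $\Sel_2(E^J)\cong\ker\overline A_J$. If $\overline A_J$ is invertible, then $\overline A(E^J)_J=(\overline A_J)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S2), the image of $\Sel^J(E)$ under $(P_i,Q_i)_{i\in J}$ is isotropic of dimension $\#J$. In (a), the image of $\Sel_2(E)$ already has this dimension, so $\Sel^J(E)=\Sel_2(E)$. In (b), the image of $\Sel^{\{i\}}(E)$ is an isotropic line other than $\mcL_{v_i}(E)$. So $\Sel^{\{i\}}(E)=\Sel_2(E^{\{i\}})$, and this group contains $\Sel_2(E)$ with index $2$.

In (c), the map $P$ is injective, and hence bijective by dimension. Isotropy says that $\overline A$ is alternating. The last two claims follow from \eqref{eq:SelJ} and from the relation $(Q_i)_{i\in J}=\overline A_J(P_i)_{i\in J}$ on $\Sel^J(E)=\Sel^J(E^J)$.
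\end{proof}

\subsection{Interpolating Selmer groups}

Let $T$ be the $2$-adic Tate module of $E$. Over a field $L$, call a cocycle with values in $T$ or in $E[2]$ \textbf{Kummer} if its class comes from $\varprojlim E(L)/2^nE(L)$ or from $E(L)/2E(L)$, respectively. An \textbf{evaluation form} is an expression $\xi\mapsto\sum_l\varphi_l(\xi(\sigma_l))$, with finitely many $\sigma_l\in\Gal(\overline L/L)$ and $\varphi_l\in\Hom(T,\Z_2)$. Its reduction modulo $2$ can be applied to cocycles with values in $E[2]$.

\begin{lemma}\label{lem:Separate}
Let $L$ be a completion of $K$, or the maximal unramified extension of a completion at an odd finite place. Let $\overline\xi$ be a cocycle over $L$ with values in $E[2]$ that is not Kummer. Then some evaluation form vanishes on all Kummer cocycles with values in $T$ and has reduction non-zero on $\overline\xi$. This reduction vanishes on all Kummer cocycles with values in $E[2]$.
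\end{lemma}

\begin{proof}
Let $X$ and $\overline X$ be the groups of Kummer cocycles with values in $T$ and in $E[2]$. Since $E(L)/2E(L)$ is finite, $X$ is a finitely generated free $\Z_2$-module. The map $X\to\overline X$ is surjective, since both points and coboundaries lift.

The quotient of $H^1(L,T)$ by the Kummer classes embeds in the Tate module of $H^1(L,E)$, so it is torsion-free. Hence a cocycle $\xi$ with $2\xi\in X$ lies in $X$, and so $X/2X=\overline X$. Choose $\sigma_1,\dots,\sigma_n$ so that evaluation at these elements is injective on the finite group generated by $\overline X$ and $\overline\xi$. Then the image of $X$ in $T^n$ is a direct summand whose reduction does not contain the image of $\overline\xi$. The lemma follows.
\end{proof}

For a finite set $R$, let $\Lambda_R$ be the set of functions of a subset $J\subseteq R$ that have the form
\[
J\longmapsto\sum_{I\subseteq J}2^{\#I}\gamma_I\qquad\text{with }\gamma_I\in\Z_2.
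\]
This is a ring, finite and free over $\Z_2$. It is local with residue field $\F_2$, and the residue of a function is its value modulo $2$ at any $J$. For every Galois element $\sigma$, the function $J\mapsto\chi_J(\sigma)=\prod_{i\in J}(1+(\chi_i(\sigma)-1))$ belongs to $\Lambda_R$. The \textbf{corank} of a square matrix over $\Z_2$ will mean the dimension of its kernel over $\Q_2$.

\begin{proposition}\label{prop:Interpolation}
Let $E\in\mcE^\ast(B)$ with $s(E)=0$, and let $R=R(E)$. There is an $R\times R$ matrix $A$ over $\Lambda_R$, with reduction $\overline A(E)$, such that
\[
r_{2^\infty}(E^J)\leq\corank A(J)_J\qquad\text{for all }J\subseteq R.
\]
\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the infinite places, the places above $2$, and the places of bad reduction. Let $\Gamma$ be the Galois group over $K$ of the maximal pro-$2$ extension of $K(E[2])$ unramified outside $\Sigma$. It acts on $T$, and the $\chi_i$ factor through it. So does every cocycle with values in $E[2]$ or in $T\otimes\chi_J$ that is unramified outside $\Sigma$. The group $\Gamma$ is topologically finitely generated. Choose a surjection $\widetilde\Gamma\to\Gamma$ from a free profinite group on $N$ generators.

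Let $\sigma\in\widetilde\Gamma$ act on $T\otimes\Lambda_R$ by $\sigma\otimes(J\mapsto\chi_J(\sigma))$, and let $Z$ be the module of continuous cocycles. A cocycle on a free group can take arbitrary values on the generators, so $Z=(T\otimes\Lambda_R)^N$ is free of rank $2N$. Specializing at $J$ gives all cocycles of $\widetilde\Gamma$ in $T\otimes\chi_J$, and reducing gives all cocycles in $E[2]$. An evaluation form defines a $\Lambda_R$-linear form on $Z$, once the images of its elements $\sigma_l$ in $\Gamma$ have been lifted to $\widetilde\Gamma$.

Let $\mathcal H$ be the following collection of linear forms on $Z$.
\begin{enumerate}[label=(\roman*)]
\item The coordinates of $\xi(\sigma)$, for all $\sigma$ in the kernel of $\widetilde\Gamma\to\Gamma$.
\item Two forms in $\Hom(T^N,\Z_2)$ whose reductions are independent on the coboundaries with values in $E[2]$. These exist since $E(K)[2]=0$. Every cohomology class, with values in $E[2]$ or in any $T\otimes\chi_J$, then has a unique representative killed by both forms. We call this representative \textbf{normalized}.
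\item For each $v\in\Sigma$ that is neither a neutral real place $v_i'$ nor a pivot $v_i$ with $i\in R$, all evaluation forms over $L_v$ that vanish on the Kummer cocycles with values in $T$. Here $L_v=K_v$ if all $\chi_J$ are trivial at $v$. Otherwise (S3) applies to $v$, and $L_v=K_v^{\nr}$. In both cases every $E^J$ is identified with $E$ over $L_v$.
\end{enumerate}
By Lemma \ref{lem:Separate} and (S3), the common kernel of the reductions of these forms is the space of normalized representatives of $\Sel^R(E)$.

For $i\in R$, apply Lemma \ref{lem:Separate} over $K_{v_i}$ to $E$ and to $E^{\{i\}}$. This gives forms $\widetilde P_i$ and $\widetilde Q_i$ on $Z$ that vanish on the local Kummer cocycles of $E$ and of $E^{\{i\}}$, respectively. On cocycles of $\Gamma$ with values in $E[2]$ they reduce to $P_i$ and $Q_i$.

By Lemma \ref{lem:Linear}(c), the reductions of the $\widetilde P_j$ and of $2N-\#R$ suitable members of $\mathcal H$ form a basis of the dual of the reduction of $Z$. Since $\Lambda_R$ is local, the forms themselves are a basis of the dual of $Z$. We can therefore write
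\[
\widetilde Q_i\equiv\sum_{j\in R}A_{ij}\widetilde P_j\quad\text{modulo the span of }\mathcal H,
\]
with $A_{ij}\in\Lambda_R$. Restricting to $\Sel^R(E)$ shows that $A$ reduces to $\overline A(E)$.

Finally, the group $\varprojlim\Sel_{2^n}(E^J)\subseteq H^1(K,T\otimes\chi_J)$ has rank $r_{2^\infty}(E^J)$. Let $\xi$ be the normalized representative of one of its elements. Then $\xi$ is killed by the specializations at $J$ of all forms in $\mathcal H$, of the $\widetilde P_j$ with $j\notin J$, and of the $\widetilde Q_i$ with $i\in J$. So the vector $(\widetilde P_j(\xi))_{j\in J}$ determines $\xi$ and lies in the kernel of $A(J)_J$.
\end{proof}

\section{Counting Selmer elements with prescribed localizations}\label{sec:Moment}

\subsection{The first moment}

The next result is an upper bound form of the $2$-Selmer count of \cite{BS15,BSW26}. We also need classes that are not locally soluble for any twist, so we give a proof. It follows the adelic presentation in \cite{Poo13}.

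\begin{proposition}\label{prop:Moment}
Let $R\subseteq\{1,\dots,r\}$ and $z\in(\F_2^2)^R$. Let $\mcC$ be a set of elliptic curves of density $\delta$, defined by finitely many local conditions, in which $v_i$ is a pivot for all $i\in R$. Consider the pairs $(E,\xi)$ in which $E\in\mcC\cap\mcE_K(B)$ is generic and $\xi\in\Sel^R(E)$ is non-zero with $(P_i(\xi),Q_i(\xi))_{i\in R}=z$. The number of such pairs is at most
\[
\left(2^{1-\#R}\delta+o(1)\right)\#\mcE_K(B),
\]
as a function of $B$.
\end{proposition}

\begin{proof}
Fix $\mfc$, and let $\Omega=\prod\Omega_v\subseteq\Omega_\mfc$ be the region defined by $\mcC$. In this proof we treat $K_\infty$ as a single completion. By \eqref{eq:Count}, it suffices to show that the number of such pairs with a given model in $\lambda\ast\Omega$ is at most $(2^{1-\#R}\vol(\Omega)+o(1))B^{5/6}$.

Let $G=\PGL_2$ act on the space $V$ of binary quartic forms. Let $\pi:V\to\A^2$ send $f$ to $(-I(f)/3,-J(f)/27)$, where $I$ and $J$ are the usual invariants. We use the following facts from \cite[\S3.1]{BS15}. If $\Delta\neq0$, then the fiber over $(a,b)$ is the geometric orbit of $f_0=x^3y+axy^3+by^4$, and the stabilizer of $f_0$ is $E[2]$. The forms with a rational linear factor correspond to the trivial class. The Kummer class of a point $(x_0,y_0)$ corresponds to
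\begin{equation}\label{eq:Quartic}
\tfrac14x^4-\tfrac32x_0x^2y^2-2y_0xy^3-\left(a+\tfrac34x_0^2\right)y^4.
\end{equation}
The vector $z$ determines every $\ob_v(\xi)$, so all the classes being counted have the same image $\beta\in H^1(K,G)$. Replace $G$ and $V$ by their twists by $\beta$. By \cite[Proposition 1]{BGW15}, over $K$ and over its completions, the rational orbits in the fiber over $(a,b)$ correspond bijectively to the classes in $H^1(\,\cdot\,,E[2])$ with image $\beta$.

Call $f\in V(K_v)$ \textbf{relevant} if $\pi(f)\in\Omega_v$, if $\Delta\neq0$, and if the class of $f$ satisfies the condition imposed on $\xi$ at $v$. We claim that some compact set $C_v$ meets every relevant orbit, and that $C_v=V(\O_v)$ will do for almost all $v$. There are three kinds of condition.
\begin{itemize}
\item The class is Kummer for $E$. If $(a,b)$ is bounded, then points with $|x_0|_v$ large lie in $2E(K_v)$. If $v$ is finite and odd and $a,b\in\O_v$, then so do all non-integral points. So we may use $f_0$ and \eqref{eq:Quartic}.
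\item The class is Kummer for the twist by $\epsilon_v$. Multiplying $f$ by a fixed scalar reduces this to the first case.
\item The class has $\ob_v=1$. Then $\pi$ vanishes only at $0\in V(K_v)$, since a non-zero form with vanishing invariants has a distinguished root, which would be a point on the conic attached to $\beta$. Since $\pi$ is weighted homogeneous, it is proper.
\end{itemize}

Let $\Sigma$ be a large finite set of places. For $v\in\Sigma$, choose a continuous compactly supported function $\psi_v\geq0$ that is at least $1$ on $W_vC_v$, where $W_v$ is a compact neighborhood of the identity in $G(K_v)$. Define
\[
\phi_v(f)\defeq\psi_v(f)\Big/\int_{G(K_v)}\psi_v(gf)\,dg
\]
for relevant $f$, and $\phi_v(f)\defeq0$ otherwise. This function is bounded, has compact support, and is continuous outside a closed set of measure zero. For $v\notin\Sigma$, let $\phi_v$ be the indicator function of $V(\O_v)$ divided by $\vol(G(\O_v))$. Here the measures on the groups $G(K_v)$ come from an invariant differential form over $K$. Their product is the Tamagawa measure, for which $G(K)\backslash G(\A_K)$ has volume $2$ \cite{Wei82}. In all cases $\int\phi_v(gf)\,dg\geq1$ for relevant $f$.

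The Jacobian of $\pi$ with respect to these differential forms is a constant $c\in K^\times$ \cite[\S3.4]{BS15}. Hence, for $v\in\Sigma$,
\[
\int_{V(K_v)}\phi_v=|c|_v\int_{\Omega_v}\frac{\#\{\text{relevant orbits over }(a,b)\}}{\#E(K_v)[2]}\,da\,db.
\]
By (S1), the integrand is $|2|_v^{-1}$ multiplied by $1/2$ for each $v_i$, $i\in R$, that $v$ accounts for. For $v\notin\Sigma$, both $\int\phi_v$ and $\vol(\Omega_v)$ are $1+O(q_v^{-2})$. Put $\phi\defeq\prod\phi_v$. By the product formula,
\begin{equation}\label{eq:Mass}
\int_{V(\A_K)}\phi\longrightarrow2^{-\#R}\vol(\Omega)\qquad\text{as $\Sigma$ grows.}
\end{equation}

Let $\mcV$ be the set of $f\in V(K)$ that give a non-zero class on a generic curve. Such $f$ have trivial stabilizer in $G(K)$. Since $\pi(\lambda^2f)=\lambda\ast\pi(f)$, unfolding shows that the number of pairs is at most
\[
\int_{G(K)\backslash G(\A_K)}\ \sum_{f\in\mcV}\phi(\lambda^{-2}g^{-1}f)\,dg.
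\]
For fixed $g$, the corresponding sum over all of $V(K)$ is a Riemann sum, equal to $(\int\phi+o(1))\lambda^{10d}$. Note that $\lambda^{10d}=B^{5/6}$. By Fatou's lemma and \eqref{eq:Mass}, it remains to show that the sum over $\mcV$ is $O(\lambda^{10d})$ uniformly in $g$.

This is clear if $\beta$ is non-trivial, since the quotient is then compact. Otherwise, by reduction theory, we may take $g$ to be $\textnormal{diag}(t^{-1},t)$ at the infinite places, with $t\geq1$, times an element of a fixed compact set. The five coefficients of a contributing form then lie in a fixed fractional ideal, and their conjugates are $O(\lambda^2t^j)$ for $j=-4,-2,0,2,4$. The extreme coefficients are non-zero, since $f$ has no rational linear factor. So the sum is empty unless $\lambda^2t^{-4}\gg1$, and in that case it has $O(\lambda^{10d})$ terms.
\end{proof}

Taking $R=\emptyset$ shows that the average of $2^{s(E)}$ over the generic curves in $\mcE_K(B)$ is at most $3+o(1)$.

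\subsection{Regular curves}

\begin{definition}[Regular curve]
Let $E\in\mcE^\ast(B)$, let $R=R(E)$, and let $n=\#R$. We call $E$ \textbf{regular} if every non-zero $\xi\in\Sel^R(E)$ with $\#\{i:P_i(\xi)=1\}\leq n^{1/4}$ satisfies
\[
\left|\#\{i:Q_i(\xi)=1\}-n/2\right|\leq n^{3/4}.
\]
\end{definition}

\begin{corollary}\label{cor:Regular}
The upper density of the curves in $\mcE^\ast(B)$ that are not regular is bounded by a function of $p$ and $r$ which tends to $0$ as $r\to\infty$.
\end{corollary}

\begin{proof}
Fix $R$ of size $n\geq\theta r/2$. By Hoeffding's inequality, at most $(n+1)^{n^{1/4}}2^{n+1}e^{-2\sqrt n}$ vectors $z$ violate the condition. Apply Proposition \ref{prop:Moment} to each of them, with $\mcC=\{E:R(E)=R\}$. The relative upper density of the irregular curves in $\mcC$ is at most $4(n+1)^{n^{1/4}}e^{-2\sqrt n}$. Now sum over $R$.
\end{proof}

\begin{lemma}\label{lem:Sampling}
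Fix $l\geq1$. Let $E$ be regular, and let $i_1,\dots,i_l$ be distinct random elements of $R(E)$, possibly required to avoid a set of bounded size. The following hold up to errors that tend to $0$ as $r\to\infty$, uniformly in $E$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $s(E)$ is bounded, then $Q_{i_1},\dots,Q_{i_l}$ restrict to independent uniformly random linear forms on $\Sel_2(E)$.
\item If $s(E)=0$, then $(\overline A_{i_ji_k})_{j,k\leq l}$ is a uniformly random alternating matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\subseteq\Sel^R(E)$ be a subspace of bounded dimension on which all but boundedly many $P_i$ vanish. By regularity, $(-1)^{Q_i(\xi)}$ has mean $o(1)$ over $i$ for every non-zero $\xi\in X$. By Fourier inversion, $Q_i|_X$ is asymptotically uniform. For (a), take $X=\Sel_2(E)$. For (b), choose the indices one at a time, and let $X$ be the preimage under $P$ of the span of the coordinate vectors already chosen.
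\end{proof}

\section{Coranks of exchangeable matrices}\label{sec:Matrices}

Throughout this section we fix $t\geq2$. Let $U\defeq\{1,\dots,t\}$, $S\defeq\{t+1,\dots,t+2m\}$, and $J\defeq U\cup S$. Split $S$ into $m$ \textbf{blocks} $\{\alpha,\alpha'\}$ of consecutive integers. Let $\Theta$ be the $S\times S$ matrix over $\F_2$ with $\Theta_{\alpha\beta}=1$ exactly when $\beta=\alpha'$. Note that $\Theta^{-1}=\Theta$. Call a $J\times J$ matrix over $\Z_2$ \textbf{bad} if its reduction modulo $2$ has a kernel of dimension $t$ and its corank is at least $2$.

\begin{theorem}\label{thm:Exchangeable}
Let $\gamma_{ij,I}$, for $i,j\in\N$ and finite $I\subset\N$, be random elements of $\Z_2$ whose joint law is invariant under permutations of $\N$. Suppose that the reductions $\overline\gamma_{ij}$ of the $\gamma_{ij,\emptyset}$ form an alternating matrix, with independent uniform entries above the diagonal. Define
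\begin{equation}\label{eq:M}
M_{ij}\defeq\sum_{I\subseteq J}2^{\#I}\gamma_{ij,I}\qquad(i,j\in J).
\end{equation}
Then the probability that $M$ is bad, conditional on $M_S\equiv\Theta\pmod2$, tends to $0$ as $m\to\infty$.
\end{theorem}

We prove two lemmas and a deterministic proposition, and then deduce the theorem in Subsection \ref{subsec:AH}.

\subsection{Homogeneous functions}

Let $\mcA$ be a finite alphabet with a distinguished letter $0$, and let $h$ be a function of finitely many $\mcA$-valued coordinates, with values in an abelian group. It has a unique expansion $h=\sum_Wh_W$ over sets $W$ of coordinates, in which the \textbf{component} $h_W$ depends only on the coordinates in $W$ and vanishes if one of them is $0$. The \textbf{degree} of $h$ is the largest $\#W$ with $h_W\neq0$. A \textbf{subcube} is obtained by fixing some coordinates and leaving the others free. Restriction to a subcube does not change the components of top degree on sets of free coordinates.

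Arrange the coordinates in $q$ rows of length $m$. A function is \textbf{homogeneous} if its value depends only on the $q$ words obtained by deleting the zeros from the rows. If $\mcA=\{0,1\}$, this means that it depends only on the row sums. The following lemma adapts an argument of Alon and Beigel \cite{AB01}.

\begin{lemma}\label{lem:Ramsey}
Fix $\mcA$, a finite abelian group $H$, integers $q,D,L$, and $\eta>0$. Let $m$ be sufficiently large, and let $h:(\mcA^m)^q\to H$ have degree at most $D$. Then all but a proportion $\eta$ of $(\mcA^m)^q$ is a disjoint union of subcubes, each with $L$ free coordinates in every row, on each of which $h$ is a homogeneous function of the free coordinates.
\end{lemma}

\begin{proof}
We prove this more generally for $h=h_1+h_2$, where $h_1$ is homogeneous and $h_2$ has degree at most $D$. We use induction on $D$. If $D=0$, leave the first $L$ coordinates of each row free.

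Let $D\geq1$, and let $m'$ be large enough for $D-1$ and $\eta/2$. Color each set $W$ of $D$ coordinates by the function $(h_2)_W$ on $\mcA^D$, listing the coordinates row by row in their natural order. By the product Ramsey theorem \cite[\S5.1]{GRS90} there is an $\ell$, independent of $h$, with the following property. In any $\ell$ consecutive columns one can choose $m'$ coordinates from each row so that the color of a set $W$ of chosen coordinates depends only on how many of its elements lie in each row.

Cut the columns into intervals of length $\ell$, and make such a choice in each interval. Call an interval \textbf{clear} at a point if all its unchosen coordinates are $0$. Different intervals are clear independently, with a fixed positive probability. So for large $m$, all but a proportion $\eta/2$ of the points have a clear interval. Freeing the chosen coordinates of the first clear interval partitions these points into subcubes.

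On such a subcube $h_1$ remains homogeneous, because only zeros lie between the free coordinates of a row. The components of $h_2$ of degree $D$ are unchanged, and their sum is homogeneous by our choice. Move this sum into $h_1$ and apply the induction hypothesis.
\end{proof}

\subsection{Matrix-valued power series}

For $1\leq a<t$, let $N_a$ be the $t\times t$ matrix with entries $1$ at $(a,a+1)$ and $(a+1,a)$, and $0$ elsewhere. Write $\e_a$ for standard basis vectors. Let $\mcP$ be the set of functions
\[
\Phi(n)=\sum_{\nu\in\Z_{\geq0}^{t-1}}\Phi_\nu\prod_{a=1}^{t-1}\binom{n_a}{\nu_a},\qquad n\in\Z_2^{t-1},
\]
whose coefficients are $t\times t$ matrices over $\Z_2$ satisfying
\begin{equation}\label{eq:Phi}
2^{|\nu|-1}\mid\Phi_\nu\ \text{ for }\nu\neq0,\qquad\Phi_{\e_a}\equiv N_a\ (\mathrm{mod}\ 2),\qquad\Phi_{2\e_a}\text{ is diagonal modulo }4.
\end{equation}
For a $t\times t$ matrix $C$, let $\mu(C)$ be the minor obtained by deleting the last row and the first column. Call $C$ \textbf{$k$-singular} if $C\equiv0\pmod2$ and $\mu(C)\equiv0\pmod{2^k}$.

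\begin{lemma}\label{lem:Series}
For every $\eta>0$ there is a $k\geq2$ such that, for all $\Phi\in\mcP$, the set of $n$ for which $\Phi(n)$ is $k$-singular has Haar measure less than $\eta$.
\end{lemma}

\begin{proof}
The set $\mcP$ is compact in the product topology on the coefficients. The measure in question decreases with $k$. It depends only on $\Phi$ modulo $2^k$, so it is continuous in $\Phi$. By Dini's theorem it suffices to show, for each $\Phi$, that the set of $n$ with $\Phi(n)\equiv0\pmod2$ and $\mu(\Phi(n))=0$ has measure zero.

We have $\Phi(n)\equiv\Phi_0+\sum n_aN_a\pmod2$. So the first condition holds on at most one class $n^0+2\Z_2^{t-1}$. Put $\Psi(w)\defeq\Phi(n^0+2w)/2$. As a polynomial in $w_a$, the binomial coefficient $\binom{n_a^0+2w_a}{\nu_a}$ has coefficients of valuation at least $-\nu_a/2$. Indeed, $\lfloor\nu_a/2\rfloor$ factors of its numerator are divisible by $2$, while $\nu_a!$ has valuation at most $\nu_a-1$ when $\nu_a\geq1$. By \eqref{eq:Phi}, the entries of $\Psi$ are therefore given by power series in $w$ with coefficients tending to $0$.

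The terms with $|\nu|\geq3$ vanish modulo $4$. The terms with $\nu=\e_a+\e_b$ and $a\neq b$ do not depend on $w$ modulo $4$. Also $\binom{n+2w}{2}-\binom n2\equiv w\pmod2$. So, for $w\in\Z_2^{t-1}$,
\[
\Psi(w)\equiv\Psi(0)+\sum_aw_a(N_a+D_a)\pmod2,
\]
where the $D_a$ are diagonal. Deleting the last row and first column of $\sum w_a(N_a+D_a)$ leaves a triangular matrix with diagonal $w_1,\dots,w_{t-1}$. Hence $\mu(\Psi(w))$ is congruent modulo $2$ to $w_1\cdots w_{t-1}$ plus a polynomial of degree less than $t-1$. Its sum over $w\in\{0,1\}^{t-1}$ is therefore odd. Thus $\mu(\Psi(w))$ is a non-zero convergent power series, and its zero set has measure zero by Strassmann's theorem and Fubini's theorem.
\end{proof}

\subsection{Varying the border of a matrix}

\begin{proposition}\label{prop:Border}
For $y=(y_{u\alpha})\in\{0,1\}^{U\times S}$, let $M(y)$ be given by \eqref{eq:M}, where each $\gamma_{ij,I}$ is a $\Z_2$-valued function of those $y_{u\alpha}$ for which both $u$ and $\alpha$ lie in $I\cup\{i,j\}$. Suppose that $M_S\equiv\Theta$ and $M_{u\alpha}\equiv M_{\alpha u}\equiv y_{u\alpha}\pmod2$. Then the proportion of $y$ for which $M(y)$ is bad is bounded by a function of $t$ and $m$ which tends to $0$ as $m\to\infty$.
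\end{proposition}

\begin{proof}
Let $M_{US}$ and $M_{SU}$ be the off-diagonal parts of $M$, and form the Schur complement
\[
C(y)\defeq M_U-M_{US}M_S^{-1}M_{SU}.
\]
If $M(y)$ is bad, then $C(y)\equiv0\pmod2$ and $C(y)$ has corank at least $2$. So $C(y)$ is $k$-singular for every $k$. Fix $\eta>0$ and take $k$ as in Lemma \ref{lem:Series}. We will cover most $y$ by subcubes on which $C$ is congruent modulo $2^k$ to a member of $\mcP$.

\medskip
\noindent\emph{Step 1: The components of $C$.} Regard $C$ as a function of the coordinates $y_\alpha\defeq(y_{u\alpha})_{u}\in\{0,1\}^U$, for $\alpha\in S$. We claim the following.
\begin{enumerate}[label=(\Alph*)]
\item The entries of $C_W$ have valuation at least $\#W/2-1$.
\item Suppose that $\#W=4$, that two of the $y_\alpha$ with $\alpha\in W$ equal $\e_a$, and that the other two equal $\e_b$, where $a\neq b$. Then $C_W(y)$ is diagonal modulo $4$.
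\end{enumerate}

Say that a function has \textbf{weight} $w$ if it is a convergent sum of terms $2^jg$, where $g$ is $\Z_2$-valued and depends on at most $2j+w$ coordinates. Weights add under multiplication. The term of \eqref{eq:M} indexed by $I$ depends on at most $\#I$ coordinates for an entry of $M_U$, and on at most $\#I+1$ coordinates for an entry of $M_{US}$ or $M_{SU}$. These matrices therefore have weights $0$, $1$, and $1$.

Write $M_S=M_0+M_1$, where $M_0$ collects the terms with $I\cap U=\emptyset$. Then $M_0$ is constant, and $M_0\equiv\Theta\pmod2$. Each term of $M_1$ has $\#I\geq1$ and depends on at most $\#I+1\leq2\#I$ coordinates. So $M_1$ is even and has weight $0$. By the geometric series, $M_S^{-1}$ has weight $0$. Thus $C$ has weight $2$, which proves (A).

For (B), note that
\[
C\equiv M_U-M_{US}M_0^{-1}M_{SU}+M_{US}M_0^{-1}M_1M_0^{-1}M_{SU}\pmod4.
\]
Modulo $4$, the first two summands are sums of functions of at most three coordinates. The $(c,c')$ entry of the third summand is congruent to
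\[
2\sum_{\alpha,\beta\in S}\ \sum_{u\in U}y_{c\alpha'}\,\gamma_{\alpha\beta,\{u\}}\,y_{c'\beta'},
\]
and $\gamma_{\alpha\beta,\{u\}}$ depends only on $y_{u\alpha}$ and $y_{u\beta}$. A term of this sum has a component of degree $4$ only for $W=\{\alpha,\beta,\alpha',\beta'\}$, and that component is a multiple of $y_{c\alpha'}y_{u\alpha}y_{u\beta}y_{c'\beta'}$. If this product is non-zero in the situation of (B), then $y_\alpha=y_\beta=\e_u$. The remaining two coordinates are then equal to each other, which forces $c=c'$. This proves (B).

Both properties survive restriction to a subcube. Indeed, a component $C_W$ then changes by components $C_{W'}$ with $W'\supsetneq W$, and these vanish modulo $4$ when $\#W'\geq5$. We also record that
\begin{equation}\label{eq:Cmod2}
C_{cc'}\equiv\text{constant}+\sum_{\alpha\in S}y_{c\alpha}y_{c'\alpha'}\pmod2.
\end{equation}

\medskip
\noindent\emph{Step 2: Switches.} Now treat each block as a single coordinate, with alphabet $\{0,1\}^U\times\{0,1\}^U$. By (A), the function $C$ modulo $2^k$ has degree at most $2k+1$. By Lemma \ref{lem:Ramsey} with $q=1$, at the cost of a proportion $\eta$ of the points, we may restrict to a subcube with $2L$ free blocks on which $C$ modulo $2^k$ is homogeneous. Here $L$ is as large as we please if $m$ is large.

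Group the free blocks into $L$ \textbf{couples} of consecutive blocks. For $1\leq a<t$, consider the following four states of a couple:
\begin{align*}
\sigma_1&=\big((\e_a,\e_{a+1}),(0,0)\big), & \tau_1&=\big((0,\e_{a+1}),(0,0)\big),\\
\sigma_0&=\big((\e_a,0),(0,\e_{a+1})\big), & \tau_0&=\big((0,0),(0,\e_{a+1})\big).
\end{align*}
A couple in state $\sigma_0$ or $\sigma_1$ will be called a \textbf{switch of type $a$}. Write $[\sigma]$ for the operation of putting a given couple into state $\sigma$.

By homogeneity, $[\tau_1]C\equiv[\tau_0]C\pmod{2^k}$, whatever the states of the other free blocks. So on $C$ modulo $2^k$ the difference operator $[\sigma_1]-[\sigma_0]$ agrees with
\[
[\sigma_1]-[\sigma_0]-[\tau_1]+[\tau_0].
\]
By inspection, this last operator kills every function that depends on at most one of the four coordinates $y_\alpha$ of the couple. Hence an iterated difference in $j$ distinct couples involves only those $C_W$ for which $W$ meets each of these couples at least twice. We draw three conclusions modulo $2^k$.
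\begin{itemize}
\item By (A), every $j$-fold difference is divisible by $2^{j-1}$.
\item By \eqref{eq:Cmod2}, a single difference of type $a$ is congruent to $N_a$ modulo $2$.
\item A double difference in two couples of the same type $a$ is diagonal modulo $4$. Indeed, by (A) only sets $W$ with exactly two coordinates in each couple contribute. Such a $C_W$ vanishes unless all four of its coordinates are non-zero. In that case each couple supplies one $\e_a$ and one $\e_{a+1}$, and (B) applies.
\end{itemize}

\medskip
\noindent\emph{Step 3: Conclusion.} Let $L'$ be large. If $L$ is large enough, then all but a proportion $\eta$ of our subcube consists of points with at least $L'$ switches of every type. Let the first $L'$ switches of each type vary between $\sigma_0$ and $\sigma_1$. This partitions those points into cubes $(\{0,1\}^{L'})^{t-1}$. On each of these, $C$ modulo $2^k$ has degree at most $k$ by Step 2.

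Apply Lemma \ref{lem:Ramsey} again, with $q=t-1$ and $\mcA=\{0,1\}$. At the cost of a further proportion $\eta$, we may restrict to a subcube with $L''\geq k$ free switches of each type, on which $C$ modulo $2^k$ depends only on the numbers $n_a$ of free switches of type $a$ in state $\sigma_1$. The coefficients of its expansion in the products $\prod\binom{n_a}{\nu_a}$ are iterated differences. By Step 2 they lift to matrices satisfying \eqref{eq:Phi}. So $C\equiv\Phi(n)\pmod{2^k}$ on this subcube, for some $\Phi\in\mcP$.

The function $\Phi$ modulo $2^k$ involves only $|\nu|\leq k$, so it is periodic modulo $2^{2k}$. The $n_a$ are independent binomial variables, and they become equidistributed modulo $2^{2k}$ as $L''\to\infty$. By Lemma \ref{lem:Series}, for large $L''$ the matrix $C$ is $k$-singular on a proportion at most $2\eta$ of the subcube.

Choosing in turn $k$, $L''$, $L'$, $L$, and $m$, we find that $M(y)$ is bad for a proportion at most $5\eta$ of all $y$.
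\end{proof}

\subsection{Proof of Theorem \ref{thm:Exchangeable}}\label{subsec:AH}

We use the Aldous--Hoover theorem for jointly exchangeable arrays \cite[Theorem 7.22]{Kal05}. It allows us to realize the array on a space carrying independent uniform variables $\zeta_H\in[0,1]$, indexed by the finite sets $H\subset\N$, so that $\gamma_{ij,I}$ is a measurable function of the $\zeta_H$ with $H\subseteq I\cup\{i,j\}$. This function is the same for index sets that correspond under relabeling.

Let $\kappa(\zeta_\emptyset,\zeta_{\{i\}},\zeta_{\{j\}})$ be the conditional expectation of $(-1)^{\overline\gamma_{ij}}$ given these three variables. By hypothesis, $(-1)^{\overline\gamma_{13}+\overline\gamma_{14}+\overline\gamma_{23}+\overline\gamma_{24}}$ has mean zero. This mean equals
\[
\int\left(\int\kappa(x_0,x_1,x)\,\kappa(x_0,x_2,x)\,dx\right)^2dx_0\,dx_1\,dx_2.
\]
So for almost every $x_0$, the integral operator with kernel $\kappa(x_0,\cdot,\cdot)$ has zero product with its adjoint. Hence $\kappa=0$ almost everywhere.

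Now condition on all the $\zeta_H$ other than the $\zeta_{\{u,\alpha\}}$ with $u\in U$ and $\alpha\in S$. This determines whether $M_S\equiv\Theta\pmod2$. Since $\kappa=0$, each $\overline\gamma_{u\alpha}$ is still a fair bit, and it is determined by $\zeta_{\{u,\alpha\}}$. We may therefore sample $\zeta_{\{u,\alpha\}}$ in two stages. First draw two values, from its conditional laws given $\overline\gamma_{u\alpha}=0$ and given $\overline\gamma_{u\alpha}=1$. Then choose between them with an independent fair bit $y_{u\alpha}$. Conditional on everything except these bits, and on $M_S\equiv\Theta\pmod2$, the matrix $M$ almost surely satisfies the hypotheses of Proposition \ref{prop:Border}. The theorem follows by averaging. \qed

\section{Ranks of elliptic curves}\label{sec:Ranks}

\subsection{Elliptic curves over rich fields}

By Proposition \ref{prop:Rich}, Theorem \ref{thm:Main} is a consequence of the following statement.

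\begin{theorem}\label{thm:Rich}
For every $p$ and $\varepsilon>0$, if $r$ is large enough, then conclusions \textnormal{(a)--(d)} of Theorem \ref{thm:Main} hold for every $(p,r)$-rich field $K$ and all sufficiently large $B$.
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence of $(p,r)$-rich fields $K$, with $r\to\infty$, over each of which one of the conclusions fails for arbitrarily large $B$. Limits below are taken along this sequence, and we pass to subsequences freely.

By \eqref{eq:Star}, Corollary \ref{cor:Regular}, Proposition \ref{prop:Moment}, and Lemma \ref{lem:Negligible}(a), we may choose such a $B$ for each field so that:
\begin{itemize}
\item all but a proportion $o(1)$ of $\mcE_K(B)$ consists of regular curves in $\mcE^\ast(B)$;
\item the average of $2^{s(E)}$ over the generic curves is at most $4$;
\item the non-generic curves contribute $o(1)$ to the average rank.
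\end{itemize}
In particular, the distribution of $s(E)$ is tight.

Choose $E\in\mcE^\ast(B)$ uniformly at random, and then a uniformly random ordering of $R(E)$. Use this ordering to identify $R(E)$ with $\{1,\dots,\#R(E)\}$. By Lemma \ref{lem:Twist}(a), for every fixed finite $J\subset\N$,
\begin{equation}\label{eq:Invariance}
E^J\text{, with the same ordering, has the same law as }E.
\end{equation}

\medskip
\noindent\emph{Root numbers and $2$-Selmer ranks.} By Lemmas \ref{lem:Twist}(c) and \ref{lem:Linear}, twisting by $\{1\}$ changes the root number and changes $s(E)$ by $\pm1$. So by \eqref{eq:Invariance}, the root number and the parity of $s(E)$ are each exactly equidistributed on $\mcE^\ast(B)$. This gives (d).

Let $p_j$ be the limit of $\Prob(s(E)=j)$. By tightness, $\sum p_j=1$. The Selmer rank goes up exactly when $Q_1$ vanishes on $\Sel_2(E)$. By Lemma \ref{lem:Sampling}(a), for a regular curve with $s(E)=j$ this has probability $2^{-j}+o(1)$. By \eqref{eq:Invariance}, the transitions $j\to j+1$ and $j+1\to j$ are equally likely. Hence
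\[
2^{-j}p_j=(1-2^{-j-1})p_{j+1}.
\]
These relations force $p_j=\rho_j$, which gives (c).

\medskip
\noindent\emph{A limiting array.} Condition on $s(E)=0$, an event whose probability tends to $\rho_0>0$. For each such curve fix a matrix $A$ as in Proposition \ref{prop:Interpolation}, and write
\[
A_{ij}(J)=\sum_{I\subseteq J}2^{\#I}\gamma_{ij,I}.
\]
Since $\Z_2$ is compact and $\#R(E)\to\infty$, we may assume that the random arrays $(\gamma_{ij,I})$ converge in law to an array indexed by $\N$. The limit is invariant under permutations, because the ordering is random. By Lemma \ref{lem:Sampling}(b), it satisfies the remaining hypothesis of Theorem \ref{thm:Exchangeable}.

\medskip
\noindent\emph{Coranks.} We claim that $\Prob(r_{2^\infty}(E)\geq2)\to0$. Otherwise, by tightness and (S5), there are $t\geq2$ and $\delta>0$ such that the event
\[
s(E)=t\quad\text{and}\quad r_{2^\infty}(E)\geq2
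\]
has probability at least $\delta$ along a subsequence. Fix $m$, and let $U$, $S$, $J$, and $\Theta$ be as in Section \ref{sec:Matrices}.

Suppose that $E$ is regular and lies in this event. By Lemma \ref{lem:Sampling}(a), the map $(Q_u)_{u\in U}:\Sel_2(E)\to\F_2^U$ is an isomorphism with probability $\prod_{j=1}^t(1-2^{-j})+o(1)$, which exceeds $1/4$. When it is, Lemma \ref{lem:Linear}(a) gives $s(E^U)=0$.

By \eqref{eq:Invariance}, the curve $E^U$ is regular with probability $1-o(1)$. Given $E$ and the first $t$ indices, Lemma \ref{lem:Sampling}(b) then shows that $\overline A(E^U)_S=\Theta$ with probability $2^{-m(2m-1)}+o(1)$.

When all of this happens, put $E_0\defeq E^J$. By Lemma \ref{lem:Linear}(c), we have $s(E_0)=0$ and $\overline A(E_0)_S=\Theta$. Since $E=E_0^J$, Lemma \ref{lem:Linear}(c) and Proposition \ref{prop:Interpolation} show that the matrix $A(J)_J$ attached to $E_0$ is bad. By \eqref{eq:Invariance}, $E_0$ has the same law as $E$. Therefore
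\[
\Prob\left(\overline A_S=\Theta\text{ and }A(J)_J\text{ is bad}\ \middle|\ s(E)=0\right)\geq\frac\delta4\,2^{-m(2m-1)}-o(1).
\]
This event is a closed condition on finitely many of the $\gamma_{ij,I}$. So it has probability at least $\frac\delta42^{-m(2m-1)}$ for the limiting array. For that array, the event $M_S\equiv\Theta\pmod2$ has probability exactly $2^{-m(2m-1)}$. Thus the conditional probability in Theorem \ref{thm:Exchangeable} is at least $\delta/4$ for every $m$. This contradiction proves the claim.

By (S5), the parity of $r_{2^\infty}(E)$ is equidistributed on $\mcE^\ast(B)$. So the claim gives (a). Finally, a generic curve has rank at most $r_{2^\infty}(E)\leq s(E)$, and $s(E)^2\leq2\cdot2^{s(E)}$. By the Cauchy--Schwarz inequality, the curves with $r_{2^\infty}(E)\geq2$ contribute $o(1)$ to the average rank. This gives (b).

Thus all four conclusions hold for some member of our sequence, contrary to its choice.
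\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Tower}]
If $K_0$ is totally real, let $p=\infty$. Otherwise let $p\geq5$ be a prime that splits completely in $K_0$. Suppose that $K_{n-1}$ has been constructed, with all places above $p$ of completion $\Q_p$. Adjoin square roots of integers that are squares in $\Q_p$ until the degree is at least the integer $r$ that Theorem \ref{thm:Main} attaches to $\varepsilon=1/n$. Call the resulting field $F$, and let $K_n=F(\sqrt D)$ be a field supplied by the last assertion of that theorem.
\end{proof}

\begin{remark}
The characters $\chi_i$ act in the same way on the elliptic curves admitting any level structure that contains $-I$, and Section \ref{sec:Matrices} does not depend on the family. To treat the families counted in \cite{Phi22} one would need an analogue of Proposition \ref{prop:Moment}, together with control of the primes whose squares divide the discriminant. We do not have these in general.
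\end{remark}

\end{document}
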